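\documentclass{amsproc}

\usepackage{amsmath}
\usepackage{amsfonts}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}

\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\numberwithin{equation}{section}

\newcommand{\RR}{\mathbf{R}}
\newcommand{\NN}{\mathbf{N}}
\newcommand{\ZZ}{\mathbf{Z}}
\newcommand{\QQ}{\mathbf{Q}}
\newcommand{\CC}{\mathbf{C}}
\newcommand{\OO}{\mathcal{O}}

\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\mld}{mld}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\mult}{mult}
\newcommand{\nvol}{\widehat{\vol}}

\begin{document}

\title{Flips and the Big Cone}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\section{Introduction}

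Much of the interest in minimal log discrepancies comes from the problem of Termination of Flips. Shokurov showed in \cite{shokurov} that termination follows from two properties of these invariants, lower semicontinuity and the ascending chain condition (ACC). This motivated the study of minimal log discrepancies through jet schemes in \cite{EMY} and \cite{EM}. Proofs of lower semicontinuity in general have now appeared in preprints of Landi \cite{landi} and Liu \cite{liu}, while the ACC remains open. The purpose of this paper is to show that the ACC is not needed as long as the flips take place inside the big cone. In every dimension, the nef cones of the varieties in an infinite sequence of flips must escape to the boundary of that cone.

Our setting is the following. Let $(X,\Delta)$ be a $\QQ$--factorial projective klt pair over $\CC$, with $\Delta$ a $\QQ$--divisor, and let
\begin{equation}\label{sequence}
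X=X_0\dashrightarrow X_1\dashrightarrow X_2\dashrightarrow\cdots
\end{equation}
be a sequence of $(K_X+\Delta)$--flips. We assume no positivity for $\Delta$ or $K_X+\Delta$, and we impose no rule on the choice of the extremal rays. Strict transform identifies all the real N\'eron--Severi spaces $N^1(X_i)$ with $N^1(X)$, preserving the big cone. We denote by $W(X,\Delta)\subseteq N^1(X)$ the linear span of $K_X$ and of the irreducible components of $\Delta$.

Termination of arbitrary sequences of flips is known in low dimensions (see \cite{KM}, and \cite{openai} and \cite{ji} for recent results). In arbitrary dimension, Hashizume proved it in \cite{hashizume} for klt pairs with big boundary. Earlier, Han, Qi and Zhuang \cite{HQZ} had bounded the singularities that occur when $K_X+\Delta$ is big. In these results the positivity belongs to the pair, and so it constrains every step. In our main result it is only required of infinitely many of the $X_i$, and it may come from any divisor class.

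\begin{theorem}\label{theorem_introduction}
Suppose that the sequence {\rm (\ref{sequence})} is infinite. Let $I\subseteq\NN$ be an infinite set, and for $i\in I$ let $D_i\in N^1(X)$ be a class that is nef on $X_i$. If the $D_i$ converge to $D$, then no class in $D+W(X,\Delta)$ is big. In particular, a compact subset of the big cone meets the nef cone of $X_i$ for only finitely many $i$.
\end{theorem}

The case $D=0$ recovers termination for pairs such that one of $\Delta$, $K_X+\Delta$ and $-(K_X+\Delta)$ is big. In general, $D$ need not be an adjoint class, it may be positive on some flipping rays and negative on others, and nothing is assumed about the $X_i$ with $i\notin I$. Here are two consequences. The first is a termination criterion that does not involve the boundary or the canonical class.

\begin{corollary}\label{cor_movable}
Let $X$ be a normal $\QQ$--factorial projective variety such that every nonzero class in the closure of the cone of movable divisors is big. For every klt pair $(X,\Delta)$, every sequence of $(K_X+\Delta)$--flips terminates.
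\end{corollary}

The second extends the local discreteness of extremal rays in the Cone Theorem from one step of the Minimal Model Program to the whole program. For arbitrary divisors, base loci need not behave in a locally finite way inside the big cone, as Lesieutre showed in \cite{lesieutre}.

\begin{theorem}\label{theorem_finiteness}
Let ${\mathcal C}\subseteq N^1(X)$ be a compact set such that $D+W(X,\Delta)$ contains a big class for every $D\in{\mathcal C}$; for example, any compact subset of the big cone. There are only finitely many sequences of $(K_X+\Delta)$--flips starting from $X$ such that the nef cone of $X_i$ meets ${\mathcal C}$ for every $i\geq 1$, and all of them are finite.
\end{theorem}

We do not prove Termination of Flips in general. The case left open is that of nef cones tending to a face of the pseudo-effective cone that is cut out by a hyperplane containing $W(X,\Delta)$; see Corollary~\ref{cor_tangent}.

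The proof has two parts. We first bound the Cartier index of every Weil divisor on $X_i$, for $i\in I$. This uses the normalized volume, following the method of \cite{HQZ}, and the finite degree formula of Xu and Zhuang \cite{XZ}. The point we add is that a class which is nef on $X_i$ has uniformly mild members on $X_i$, no matter how the intermediate flips affect it. We then show that, given lower semicontinuity, a bound on the index along a subsequence can replace the ACC. The count of algebraic cycles that concludes this part is Shokurov's.

\bigskip

In \S 2 we compare divisors and log discrepancies on the various $X_i$. In \S 3 we introduce a subspace of \emph{tame} classes, which contains $W(X,\Delta)$. The bound on Cartier indices is proved in \S 4, and \S 5 contains the argument with minimal log discrepancies. We put these together in \S 6, where we prove a slightly stronger form of Theorem~\ref{theorem_introduction} and deduce its consequences. Two standard facts are proved in the Appendix.

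\section{Divisors along a sequence of flips}

We follow the terminology of \cite{KM}, and we put $n=\dim(X)$. If $E$ is a divisor over a normal variety $Y$, we denote its center by $c_Y(E)$. For an $\RR$--Cartier divisor $L$ on $Y$, the coefficient of $E$ in the pull-back of $L$ is $\ord_E(L)$. The log discrepancy of a pair $(Y,B)$ with respect to $E$ is $a(E;Y,B)$, and we write $a(E;Y)$ when $B=0$.

Each step in (\ref{sequence}) is the flip $X_i\to Z_i\leftarrow X_{i+1}$ of an extremal ray. We denote by $L^{(i)}$ the strict transform on $X_i$ of a divisor $L$ on $X$. All the pairs $(X_i,\Delta^{(i)})$ are $\QQ$--factorial, projective and klt. We abbreviate
$$a_i(E):=a(E;X_i,\Delta^{(i)}).$$

Let $F_i\subset X_i$ and $F_i^+\subset X_{i+1}$ be the flipping and the flipped locus, so that $X_i\smallsetminus F_i\simeq X_{i+1}\smallsetminus F_i^+$. By \cite[Lemma 3.38]{KM} we have $a_{i+1}(E)\geq a_i(E)$ for every $E$, and
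\begin{equation}\label{strict}
a_{i+1}(E)>a_i(E)\iff c_{X_i}(E)\subseteq F_i\iff c_{X_{i+1}}(E)\subseteq F_i^+.
\end{equation}
Since $\Delta^{(i)}$ is effective, we get
\begin{equation}\label{monotone}
0<a_0(E)\leq a_i(E)\leq a(E;X_i).
\end{equation}

For an $\RR$--divisor $L$ on $X$ and a divisor $E$ over $X$, we put
$$\delta_i(E,L):=\ord_E(L^{(i)})-\ord_E(L).$$
This is linear in $L$.

\begin{lemma}\label{lem_delta}
For every $i$ the following hold.
\begin{enumerate}
\item[i)] The number $\delta_i(E,L)$ depends only on the numerical class of $L$. Strict transform induces an isomorphism $N^1(X)\simeq N^1(X_i)$ that identifies the big cones.
\item[ii)] If $L^{(i)}$ is nef, then $\delta_i(E,L)\leq 0$ for every $E$.
\item[iii)] We have $\delta_i(E,K_X+\Delta)=a_0(E)-a_i(E)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose a common resolution $p\colon V\to X$, $q\colon V\to X_i$ on which $E$ appears. Then $\delta_i(E,L)$ is the coefficient of $E$ in
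$$T:=q^*L^{(i)}-p^*L.$$
Since $X\dashrightarrow X_i$ is an isomorphism in codimension one, $T$ is exceptional for both $p$ and $q$.

If $L\equiv 0$, then $T$ is numerically trivial over $X_i$. The Negativity Lemma \cite[Lemma 3.39]{KM} gives $T=0$, hence also $L^{(i)}\equiv 0$. Exchanging the roles of $X$ and $X_i$, we obtain the isomorphism in i). It identifies the cones of effective classes, and therefore their interiors.

If $L^{(i)}$ is nef, then $T$ is nef over $X$. The Negativity Lemma now gives $T\leq 0$, which proves ii). For iii), note that the coefficients of $E$ in $K_V-p^*(K_X+\Delta)$ and $K_V-q^*(K_{X_i}+\Delta^{(i)})$ are $a_0(E)-1$ and $a_i(E)-1$, respectively.
\end{proof}

\section{Tame classes}

We say that a class $L\in N^1(X)$ is \emph{tame} for the sequence (\ref{sequence}) if there is a constant $C$ such that
$$|\delta_i(E,L)|\leq C\cdot a(E;X_i)$$
for every $i$ and every divisor $E$ over $X$. The tame classes form a linear subspace of $N^1(X)$. It matters that the log discrepancy on the right-hand side is taken without the boundary: this is what makes the components of $\Delta$ tame.

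\begin{proposition}\label{prop_tame}
The following classes are tame.
\begin{enumerate}
\item[i)] The class of an effective $\RR$--divisor $G$ for which there is $c>0$ such that $(X_i,cG^{(i)})$ is log canonical for every $i$.
\item[ii)] Every class in $W(X,\Delta)$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $G$ be as in i). By Lemma~\ref{lem_uniform} in the Appendix, there is $C>0$ such that $\ord_E(G)\leq C\cdot a_0(E)$ for every $E$. Since $G$ and $G^{(i)}$ are effective, (\ref{monotone}) gives
$$-C\cdot a(E;X_i)\leq-\ord_E(G)\leq\delta_i(E,G)\leq\ord_E(G^{(i)})\leq\frac{1}{c}\,a(E;X_i).$$
This proves i).

Each component of $\Delta$ satisfies the condition in i), with $c$ equal to its coefficient in $\Delta$. Moreover, Lemma~\ref{lem_delta} iii) and (\ref{monotone}) imply
$$|\delta_i(E,K_X+\Delta)|\leq a(E;X_i).$$
These classes span $W(X,\Delta)$, and we get ii).
\end{proof}

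\begin{example}\label{example_tame}
Suppose that $G\equiv K_X+\Delta$ is effective. Then $\delta_i(E,G)\leq 0$ by Lemma~\ref{lem_delta}, hence $\ord_E(G^{(i)})\leq\ord_E(G)\leq C\cdot a(E;X_i)$, with $C$ as in the above proof. Therefore every component of $G$ is tame.

Similarly, suppose that $(X,B)$ is log canonical and $K_X+B\equiv 0$. Then $\delta_i(E,K_X+B)=0$, so $(X_i,B^{(i)})$ has the same log discrepancies as $(X,B)$. Therefore every component of $B$ is tame.
\end{example}

\section{Local volumes and Cartier indices}

Let $y$ be a closed point of an $n$--dimensional klt variety $Y$. For a divisor $E$ over $Y$ with center $y$, we put
$$\mathfrak{a}_m(E):=\{f\in\OO_{Y,y}\mid\ord_E(f)\geq m\},\qquad
\vol(E):=\limsup_{m\to\infty}\frac{\dim_{\CC}\OO_{Y,y}/\mathfrak{a}_m(E)}{m^n/n!}.$$
The \emph{normalized volume} of $Y$ at $y$, introduced by Li in \cite{li}, is
$$\nvol(y,Y):=\inf_{c_Y(E)=y}a(E;Y)^n\cdot\vol(E).$$
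The usual definition allows all real valuations centered at $y$, and it gives the same number by \cite{LX}. We need the following consequence of the finite degree formula.

\begin{theorem}\label{thm_XZ}{\rm (}\cite{XZ}{\rm )}
If $y$ is a closed point of an $n$--dimensional klt variety $Y$, then the Cartier index at $y$ of every $\QQ$--Cartier Weil divisor is at most $n^n/\nvol(y,Y)$.
\end{theorem}

The next proposition adapts to our setting the local-to-global volume estimate that is used in \cite{HQZ} for pairs of general type.

\begin{proposition}\label{prop_index}
Suppose that the sequence {\rm (\ref{sequence})} is infinite. Let $I\subseteq\NN$ be an infinite set, and for $i\in I$ let $D_i$ be a class that is nef on $X_i$. Assume that the $D_i$ converge to $D$, and that $D+w$ is big for some tame class $w$. Then there is a positive integer $r$ such that $rL$ is Cartier for every $i\in I$ and every Weil divisor $L$ on $X_i$.
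\end{proposition}

\begin{proof}
Choose an ample $\QQ$--divisor $H$ on $X$ such that $D+w-H$ is big. Since the big cone is open, the set $I'$ of those $i\in I$ for which $D_i+w-H$ is big has finite complement in $I$. For $i\in I'$, fix an effective $\RR$--divisor
$$N_i\equiv D_i+w-H$$
on $X$.

We first show that there is $C>0$ such that
\begin{equation}\label{eq_alpha}
\ord_E(G^{(i)})\leq C\cdot a(E;X_i)
\end{equation}
for every $i\in I$, every effective $\QQ$--divisor $G\sim_{\QQ}H$, and every $E$. For each of the finitely many indices outside $I'$, such a bound follows from Lemma~\ref{lem_uniform} applied to $(X_i,0)$. Suppose therefore that $i\in I'$.

The divisor $M:=G+N_i$ is effective, and its class is $D_i+w$. These classes form a bounded set. Lemma~\ref{lem_uniform} thus gives $C_1>0$, independent of $i$, $G$ and $E$, such that
$$\ord_E(M)\leq C_1\cdot a_0(E)\leq C_1\cdot a(E;X_i).$$
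Since $w$ is tame, we have $\delta_i(E,w)\leq C_2\cdot a(E;X_i)$ for some constant $C_2$. Since $D_i$ is nef on $X_i$, Lemma~\ref{lem_delta} ii) gives $\delta_i(E,D_i)\leq 0$. Using Lemma~\ref{lem_delta} i), we conclude that
\begin{align*}
\ord_E(G^{(i)})\leq\ord_E(M^{(i)})&=\ord_E(M)+\delta_i(E,D_i)+\delta_i(E,w)\\
&\leq (C_1+C_2)\cdot a(E;X_i).
\end{align*}
This proves (\ref{eq_alpha}).

Now fix $i\in I$, a closed point $x\in X_i$, and a divisor $E$ with center $x$. Put $b=C\cdot a(E;X_i)$. Let $m$ be a positive integer such that $mH$ and $mH^{(i)}$ are Cartier, and trivialize $\OO_{X_i}(mH^{(i)})$ at $x$. Every member of $|mH^{(i)}|$ is the strict transform of a member of $|mH|$. By (\ref{eq_alpha}), its order along $E$ is at most $mb$. Hence the map
$$H^0(X,mH)\simeq H^0(X_i,mH^{(i)})\longrightarrow\OO_{X_i,x}/\mathfrak{a}_{\lfloor mb\rfloor+1}(E)$$
is injective. Comparing dimensions and letting $m$ go to infinity, we get $(H^n)\leq b^n\cdot\vol(E)$. As $E$ was arbitrary, it follows that
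$$\nvol(x,X_i)\geq\frac{(H^n)}{C^n}.$$

Recall that $X_i$ is $\QQ$--factorial. By Theorem~\ref{thm_XZ}, every Weil divisor on $X_i$ has Cartier index at most $N:=\lceil (nC)^n/(H^n)\rceil$ at every closed point. We may thus take $r=N!$.
\end{proof}

\section{Minimal log discrepancies along a subsequence}

Let $(Y,B)$ be an $n$--dimensional klt pair. If $V\subset Y$ is a nonempty proper closed subset, then $\mld(V;Y,B)$ is the minimum of $a(E;Y,B)$ over the divisors $E$ with $c_Y(E)\subseteq V$. If $V$ is irreducible, with generic point $\eta_V$, then $\mld(\eta_V;Y,B)$ is the minimum over the divisors with $c_Y(E)=V$. Both minima are attained on a suitable log resolution. By \cite[Proposition 2.1]{ambro}, a general closed point $y$ of an irreducible $V$ satisfies
\begin{equation}\label{eq_general_point}
\mld(y;Y,B)=\mld(\eta_V;Y,B)+\dim(V).
\end{equation}

The following statement was conjectured by Ambro in \cite{ambro}. It is the only input to our proofs that comes from a recent preprint.

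\begin{theorem}\label{thm_LSC}{\rm (}\cite[Theorem 1.1]{landi}, \cite[Theorem 1.1]{liu}{\rm )}
For every klt pair $(Y,B)$ and every real number $b$, the set of closed points $y\in Y$ such that $\mld(y;Y,B)\leq b$ is closed.
\end{theorem}

\noindent Since the minimal log discrepancy at a general point is $n$, the theorem implies that $\mld(y;Y,B)\leq n$ for every $y$.

In Shokurov's argument, the ACC is applied to the minimal log discrepancies along all the flipping loci. We only have information on some of the models. The remedy is to look, on each of these, at all the divisors that will be affected by some later flip.

\begin{proposition}\label{prop_subsequence}
Suppose that the sequence {\rm (\ref{sequence})} is infinite. For every infinite set $I\subseteq\NN$, the set
$$\Lambda:=\{a_j(E)\mid j\in I,\ E\ {\rm a\ divisor\ over}\ X\}\cap[0,n]$$
is infinite.
\end{proposition}

\begin{proof}
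Assume that $\Lambda$ is finite. We put
$$\mu_i:=\mld(F_i;X_i,\Delta^{(i)}),\qquad m_j:=\inf_{i\geq j}\mu_i.$$
Note that $\mu_i\leq n$ by Theorem~\ref{thm_LSC}, and that the sequence $(m_j)$ is nondecreasing.

We first show that there is $\alpha$ such that $\mu_i\geq\alpha$ for $i\gg 0$, with equality for infinitely many $i$. Let ${\mathcal E}_j$ be the set of divisors $E$ such that $a_i(E)>a_j(E)$ for some $i>j$. We claim that
\begin{equation}\label{eq_future}
m_j=\inf\{a_j(E)\mid E\in{\mathcal E}_j\}.
\end{equation}
Indeed, given $E\in{\mathcal E}_j$, let $i\geq j$ be the first index with $a_{i+1}(E)>a_i(E)$. By (\ref{strict}), the center of $E$ on $X_i$ lies in $F_i$, so
\begin{equation}\label{eq_first_step}
a_j(E)=a_i(E)\geq\mu_i\geq m_j.
\end{equation}
Conversely, if $i\geq j$ and $E$ computes $\mu_i$, then $E\in{\mathcal E}_j$ by (\ref{strict}), and $a_j(E)\leq a_i(E)=\mu_i\leq n$. This proves the claim.

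Suppose now that $j\in I$. The set on the right-hand side of (\ref{eq_future}) meets $[0,n]$ in a nonempty subset of the finite set $\Lambda$. Hence $m_j\in\Lambda$, and $m_j=a_j(E)$ for some $E\in{\mathcal E}_j$. It follows from (\ref{eq_first_step}) that $m_j=\mu_i$ for some $i\geq j$. Since $I$ is infinite and $\Lambda$ is finite, the nondecreasing sequence $(m_j)$ is eventually constant. Its final value $\alpha$ has the required property.

After dropping finitely many flips, we may assume that $\mu_i\geq\alpha$ for all $i$. We continue as in \cite{shokurov}. There are an integer $d\geq 0$ and an infinite set $J$ of indices such that for every $i\in J$ we have a divisor $E_i$ with
$$a_i(E_i)=\alpha,\qquad V_i:=c_{X_i}(E_i)\subseteq F_i,\qquad\dim(V_i)=d.$$
For every $i$, consider
$$T_i:=\{x\in X_i\mid\mld(x;X_i,\Delta^{(i)})\leq\alpha+d\}.$$
By Theorem~\ref{thm_LSC}, this is a closed subset of $X_i$. The $i^{\rm th}$ flip induces an isomorphism
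\begin{equation}\label{eq_open}
T_i\smallsetminus F_i\simeq T_{i+1}\smallsetminus F_i^+.
\end{equation}
If $i\in J$, then $T_i$ contains a general point of $V_i$ by (\ref{eq_general_point}). Therefore
\begin{equation}\label{eq_lost}
V_i\subseteq T_i\cap F_i.
\end{equation}

On the other hand, for every $i$ we have
\begin{equation}\label{eq_gained}
\dim(T_{i+1}\cap F_i^+)<d,
\end{equation}
meaning that the intersection is empty when $d=0$. Indeed, suppose that it contains an irreducible closed subset $V$ of dimension $d$. By (\ref{eq_general_point}), there is a divisor $E$ with center $V$ and $a_{i+1}(E)\leq\alpha$. Since $V\subseteq F_i^+$, it follows from (\ref{strict}) that $c_{X_i}(E)\subseteq F_i$ and $a_i(E)<\alpha$. This contradicts $\mu_i\geq\alpha$.

Let $h_d$ denote the rank of the group of $d$--dimensional algebraic cycles in Borel--Moore homology, as in \S 7.2. Lemma~\ref{lem_cycles}, together with (\ref{eq_open}) and (\ref{eq_gained}), gives
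$$h_d(T_{i+1})=h_d(T_{i+1}\smallsetminus F_i^+)=h_d(T_i\smallsetminus F_i)\leq h_d(T_i).$$
By (\ref{eq_lost}) and the same lemma, the inequality is strict for every $i\in J$. This is impossible, since $J$ is infinite and the $h_d(T_i)$ are nonnegative integers.
\end{proof}

\section{Termination of Flips}

By Proposition~\ref{prop_tame}, Theorem~\ref{theorem_introduction} is a special case of the following result. This version also allows the classes in Example~\ref{example_tame}.

\begin{theorem}\label{thm_main}
Suppose that the sequence {\rm (\ref{sequence})} is infinite. Let $I\subseteq\NN$ be an infinite set, and for $i\in I$ let $D_i$ be a class that is nef on $X_i$. If the $D_i$ converge to $D$, then $D+w$ is not big for any tame class $w$.
\end{theorem}

\begin{proof}
Suppose that $D+w$ is big for some tame $w$, and let $r$ be as in Proposition~\ref{prop_index}. Choose a positive integer $s$ such that $s\Delta$ has integer coefficients. For every $i\in I$, the divisor $rs(K_{X_i}+\Delta^{(i)})$ is Cartier. Hence $a_i(E)\in\frac{1}{rs}\ZZ$ for every $i\in I$ and every $E$. This contradicts Proposition~\ref{prop_subsequence}.
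\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor_movable}]
Suppose that we have an infinite sequence of flips. Fix a norm on $N^1(X)$, and choose for every $i$ a class $D_i$ of norm one that is ample on $X_i$. Each $D_i$ lies in the cone of movable divisors of $X$. A subsequence therefore converges to a nonzero class in the closure of this cone. This class is big by hypothesis, contradicting Theorem~\ref{thm_main}.
\end{proof}

For Theorem~\ref{theorem_finiteness} we also need to bound the number of choices at each step.

\begin{lemma}\label{lem_branching}
Let $(Y,B)$ be a $\QQ$--factorial projective klt pair, and ${\mathcal C}\subseteq N^1(Y)$ a compact set such that $D+W(Y,B)$ contains a big class for every $D\in{\mathcal C}$. There are only finitely many $(K_Y+B)$--flips $Y\dashrightarrow Y^+$ such that the nef cone of $Y^+$ meets ${\mathcal C}$.
\end{lemma}

\begin{proof}
Consider the flip $Y\to Z\leftarrow Y^+$ of an extremal ray $R$, and a class $D$ that is nef on $Y^+$. We first check that $D\cdot R\leq 0$. Choose $t\in\RR$ such that $D-t(K_Y+B)$ is zero on $R$. By the Contraction Theorem \cite[Theorem 3.7]{KM}, this class is pulled back from $Z$, and then so is its transform on $Y^+$. Since $K_{Y^+}+B^+$ is ample over $Z$ and $D$ is nef on $Y^+$, we get $t\geq 0$. Thus $D\cdot R\leq 0$.

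By compactness, it is enough to prove the lemma with ${\mathcal C}$ replaced by some neighborhood of a given $D_0\in{\mathcal C}$. Choose $w\in W(Y,B)$ such that $D_0+w$ is big, and write
$$D_0+w\equiv 2A+N,\qquad w\equiv s(K_Y+B)+\Gamma.$$
Here $A$, $N$ and $\Gamma$ are $\RR$--divisors, with $A$ ample, $N$ effective, and $\Gamma$ supported on $B$, and $s\in\RR$. We take the neighborhood of $D_0$ consisting of those $D$ for which $A+D-D_0$ is ample. For such $D$ we have
$$A+N-\Gamma\equiv s(K_Y+B)+D-(A+D-D_0).$$
If $D\cdot R\leq 0$, it follows that $(A+N-\Gamma)\cdot\gamma\leq s(K_Y+B)\cdot\gamma$ for a generator $\gamma$ of $R$.

Fix $\epsilon>0$ so small that $1+\epsilon s>0$, that $B':=B+\epsilon(N-\Gamma)$ is effective, and that $(Y,B')$ is klt. This choice does not depend on $D$ or $R$. We obtain
$$(K_Y+B'+\epsilon A)\cdot\gamma\leq(1+\epsilon s)(K_Y+B)\cdot\gamma<0.$$
By the Cone Theorem, there are only finitely many extremal rays on which $K_Y+B'+\epsilon A$ is negative. A flip is determined by its ray, so the lemma follows.
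\end{proof}

\begin{proof}[Proof of Theorem~\ref{theorem_finiteness}]
Suppose first that a sequence as in the statement is infinite. Choose $D_i\in{\mathcal C}$ nef on $X_i$. A subsequence converges to a point of ${\mathcal C}$, which contradicts Theorem~\ref{theorem_introduction}. Hence all such sequences are finite.

These sequences are the vertices of a rooted tree, in which an edge corresponds to adding one flip at the end. We have just seen that the tree has no infinite branch. The identification $N^1(X)\simeq N^1(X_i)$ preserves the big cone and takes $W(X,\Delta)$ to $W(X_i,\Delta^{(i)})$. We may therefore apply Lemma~\ref{lem_branching} at each vertex, and we see that every vertex has finitely many successors. By K\"onig's Lemma, the tree is finite.
\end{proof}

We end this section with a description of the case that remains open.

\begin{corollary}\label{cor_tangent}
With the notation and assumptions of Theorem~\ref{thm_main}, there is a nonzero class $\gamma\in N_1(X)$, nonnegative on all effective divisors, such that $D\cdot\gamma=0$ and $w\cdot\gamma=0$ for every tame class $w$. In particular, $\gamma$ is orthogonal to $K_X$ and to every component of $\Delta$.
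\end{corollary}

\begin{proof}
Let $W$ be the space of tame classes. Applying Theorem~\ref{thm_main} to the classes $tD_i$, for each $t\geq 0$, we see that the convex cone $\RR_{\geq 0}D+W$ is disjoint from the big cone, which is open and convex. Hence there is a nonzero linear form $\gamma$ on $N^1(X)$ that is nonnegative on the big cone and nonpositive on $\RR_{\geq 0}D+W$. It vanishes on the linear subspace $W$. Since $D$ is pseudo-effective, we also have $D\cdot\gamma=0$.
\end{proof}

\section{Appendix}

\subsection{Effective divisors in a bounded set of classes}

The following is the familiar positivity of the $\alpha$--invariant, in a form that is uniform in the numerical class.

\begin{lemma}\label{lem_uniform}
Let $(Y,B)$ be a $\QQ$--factorial projective klt pair, and ${\mathcal K}\subseteq N^1(Y)$ a bounded set. There is $C>0$ such that
$$\ord_E(G)\leq C\cdot a(E;Y,B)$$
for every effective $\RR$--divisor $G$ with class in ${\mathcal K}$ and every divisor $E$ over $Y$.
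\end{lemma}

\begin{proof}
Let $f\colon Y'\to Y$ be a projective log resolution, and write $K_{Y'}+B'=f^*(K_Y+B)$. There are a reduced simple normal crossing divisor $S$ and $\epsilon\in(0,1)$ such that $B'\leq(1-\epsilon)S$. Since $(Y',S)$ is log canonical, we have
$$a(E;Y,B)=a(E;Y',B')\geq\epsilon\cdot a(E;Y')+(1-\epsilon)\cdot a(E;Y',S)\geq\epsilon\cdot a(E;Y').$$

Let $A$ be a very ample divisor on $Y'$, and choose $M>0$ such that $(f^*L\cdot A^{\dim(Y)-1})\leq M$ for every $L\in{\mathcal K}$. Intersecting with a general complete intersection curve through a point $y\in Y'$, we see that $\mult_y(f^*G)\leq M$. On a nonsingular variety, an effective divisor whose multiplicity at every point is at most one defines a log canonical pair. (This follows from \cite[Proposition 9.5.13]{lazarsfeld} by approximating the coefficients from below.) Therefore $\ord_E(G)\leq M\cdot a(E;Y')$, and we may take $C=M/\epsilon$.
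\end{proof}

\subsection{Ranks of groups of algebraic cycles}

Let $T$ be a reduced quasi-projective scheme over $\CC$. We denote by ${\mathcal A}_d(T)$ the subspace of the Borel--Moore homology group $H^{\rm BM}_{2d}(T,\QQ)$ spanned by the classes of the $d$--dimensional irreducible closed subsets of $T$. It has finite dimension, which we denote by $h_d(T)$. For the properties of cycle classes used below, see \cite[\S 19.1]{fulton}.

\begin{lemma}\label{lem_cycles}
If $T$ is projective and $F\subseteq T$ is closed, then $h_d(T\smallsetminus F)\leq h_d(T)$, with equality if and only if $\dim(F)<d$.
\end{lemma}

\begin{proof}
Consider the exact sequence
$$H^{\rm BM}_{2d}(F,\QQ)\to H^{\rm BM}_{2d}(T,\QQ)\to H^{\rm BM}_{2d}(T\smallsetminus F,\QQ).$$
By taking closures of subvarieties, we see that the second map induces a surjection ${\mathcal A}_d(T)\to{\mathcal A}_d(T\smallsetminus F)$. If $\dim(F)<d$, then the first group vanishes, and this surjection is an isomorphism. Otherwise $F$ contains an irreducible closed subset $V$ of dimension $d$, whose class lies in the kernel. This class is nonzero, because $V$ has positive degree with respect to an ample line bundle on $T$.
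\end{proof}

\end{document}
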